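\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sgn}{sgn}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{The quantum Hikita conjecture for the cotangent bundle of $G/P$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a parabolic subgroup of a complex semisimple group $G$, and let $e$ be a principal nilpotent element of the Langlands dual Levi subalgebra. We prove the quantum Hikita conjecture of Kamnitzer, McBreen and Proudfoot for $T^*(G/P)$ in every Lie type: the specialized quantum $D$-module is isomorphic to the $D$-module of graded traces of the finite $W$-algebra of $e$. The isomorphism is unique up to a constant, and it can be chosen to send $1$ to $1$ if and only if $e$ is special in the sense of Lusztig. We deduce a refined form of the conjecture for all dual pairs of parabolic Slodowy varieties.
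\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove the quantum Hikita conjecture for the cotangent bundles of all flag varieties. Conical symplectic resolutions are expected to come in dual pairs, see \cite{BLPW}. Hikita \cite{Hikita} proposed that the cohomology ring of one member of a pair is the coordinate ring of the torus fixed scheme in the affinization of the other. In \cite{KMP}, Kamnitzer, McBreen and Proudfoot introduced K\"ahler variables on both sides. On one side they take the equivariant quantum $D$-module, with the parameter of the connection set equal to the weight $\hbar$ of the symplectic form. On the other side they take the $D$-module of graded traces of the quantized coordinate ring. They conjecture that the two modules are isomorphic away from the root hyperplanes. Each module has a distinguished element $1$, and we call an isomorphism \emph{normalized} if it sends $1$ to $1$.

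The conjecture was proved for hypertoric varieties and for $T^*(G/B)$ in \cite{KMP}, and for Kleinian resolutions in \cite{CHY}. Dinkins, Karpov and Krylov \cite{DKK} proved a version with quasimaps for ADE quivers with minuscule framing and for the Jordan quiver, which covers the flag varieties of type $A$. In general, the dual of $T^*(G/P)$ is a Slodowy variety for the Langlands dual group, and it is quantized by a finite $W$-algebra. The classical statement for this pair is known, together with its equivariant form, see \cite{Hikita}, \cite{HKM}. The earlier proofs of the quantum statement do not carry over. The cohomology of $G/P$ is usually not generated by divisors, so the modules are not cyclic as they are in \cite{KMP}, and there is usually no gauge theory to supply a common set of generators as in \cite{DKK}.

We need some notation for the statements. Let $G$ be a simply connected complex semisimple group, and $A$ a maximal torus with Lie algebra $\mathfrak a$. Let $R\supset R^+\supset\Delta$ be the roots, positive roots and simple roots, $W$ the Weyl group, and $\sigma_\alpha$ the reflection in $\alpha$. A subset $I\subset\Delta$ determines a subsystem $R_P$ with Weyl group $W_P$. Let $P$ be the parabolic subgroup with roots $(-R^+)\cup R_P$, so that the tangent weights of $\mathcal P=G/P$ at the base point are $R^+\setminus R_P^+$. The torus $T=A\times\mathbb C^*$ acts on $X=T^*\mathcal P$, where $\mathbb C^*$ acts on the fibers with weight $-\hbar$. Write $d(\alpha)$ for the image of $\alpha^\vee$ in $H_2(X,\mathbb Z)=\mathbb ZR^\vee/\mathbb ZR_P^\vee$, and put
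\[
\Sigma=\{d(\alpha)\mid\alpha\in R^+\setminus R_P^+\},\qquad
S=\mathbb C[q^\beta\mid\beta\in\mathbb N\Sigma]\Big[\frac1{1-q^d}\Bigm| d\in\Sigma\Big].
\]

The Langlands dual Lie algebra $\mathfrak g^\vee$ has Cartan subalgebra $\mathfrak a^*$. Let $\mathfrak l^\vee$ be its Levi subalgebra with roots $R_P^\vee$, and let $e$ be a principal nilpotent element of $\mathfrak l^\vee$. The center of $\mathfrak l^\vee$ is $\mathfrak z=(\mathfrak a^*)^{W_P}$, and its nonzero weights on $\mathfrak g^\vee$ are $\pm\Sigma$. For $d\in\Sigma$, let $\mathfrak g^\vee_d$ be the weight space and define
\[
m(d)=\dim\{\xi\in\mathfrak g_d^\vee\mid[e,\xi]=0\},\qquad
c(d)=\sum_{d(\alpha)=d}\frac{\sigma_\alpha\pi}{\pi},\quad\text{where }\pi=\prod_{\beta\in R_P^+}\beta.
\]
The sum $c(d)$ is an integer by Lemma \ref{integer}. Let $Q$ be the specialized quantum $D$-module of $X$, and $M$ the $D$-module of graded traces of the finite $W$-algebra of $e$, both taken over $S$. They are defined in Sections \ref{quantum} and \ref{traces}. Our main result is:

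\begin{thm}\label{main}
There is an isomorphism of graded $D$-modules $\Theta:M\to Q$ such that
\[
\Theta(1)=\prod_{d\in\Sigma}(1-q^d)^{c(d)-m(d)}.
\]
Every isomorphism of graded $D$-modules from $M$ to $Q$ is a constant multiple of $\Theta$.
\end{thm}

Comparing the exponents, we obtain

\begin{thm}\label{special}
We have $c(d)\le m(d)$ for every $d\in\Sigma$. A normalized isomorphism $M\to Q$ exists if and only if the orbit of $e$ in $\mathfrak g^\vee$ is special.
\end{thm}

Thus the normalized form of the conjecture fails for the quadric of dimension three, although the classical conjecture holds there.

Any subset $K\subset\Delta$ determines a parabolic Slodowy variety $X_K\subset X$, whose dual is quantized by a parabolic $W$-algebra. Hoang, Krylov and Matvieievskyi \cite{HKM} showed that even the classical conjecture can fail for such a pair. They also showed that it becomes true when each side is replaced by the image, modulo torsion, of the corresponding side for $X$. We define the images $M_K$ and $Q_K$ in the same way in Section \ref{slodowy}, and prove the quantum form of their theorem.

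\begin{thm}\label{refined}
For every $K\subset\Delta$ with $X_K\ne\emptyset$, the map $\Theta$ induces an isomorphism $M_K\simeq Q_K$.
\end{thm}

Here is the plan. In Section 2 we use Verma modules to identify $M$ with a $D$-module with constant coefficients. In Section 3 we do the same for $Q$ by means of the fundamental solution, and prove Theorems \ref{main} and \ref{special}. Section 4 treats the Slodowy varieties. The idea of comparing the two sides through their solutions, with Verma modules matching fixed points, appears for gauge theories in \cite{HKM} and \cite{DKK}.

\section{Graded traces for the finite $W$-algebra}\label{traces}

In this section we compute the module $M$.

\subsection{$D$-modules}
Let $Z=H_T^*(\mathrm{pt})=\mathbb C[\mathfrak a][\hbar]$ and
\[
H=H_T^*(X)=\mathbb C[\mathfrak a]^{W_P}\otimes_{\mathbb C[\mathfrak a]^W}Z.
\]
This is a free $Z$-module of finite rank. The $T$-fixed points of $X$ are indexed by $x\in W/W_P$, and $(f\otimes g)|_x=(xf)g$. For $\lambda\in\mathfrak z$, the divisor class $D_\lambda=\lambda\otimes1$ has degree $(\lambda,\beta)$ on a curve of class $\beta$. We call $\lambda$ ample if $(\lambda,d)>0$ for all $d\in\Sigma$. In that case the restrictions $D_\lambda|_x=x\lambda$ are distinct.

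Put $\partial_\lambda q^\beta=(\lambda,\beta)q^\beta$. Give $\mathfrak a^*$ and $\hbar$ degree $2$, and $S$ degree $0$. By a \emph{$D$-module} we mean a graded $S\otimes Z$-module with commuting $Z$-linear operators $\nabla_\lambda$ of degree $2$, depending linearly on $\lambda\in\mathfrak z$, such that $[\nabla_\lambda,f]=\hbar\,\partial_\lambda f$ for $f\in S$. These are the graded modules over the ring $R_{\mathrm{reg}}$ of \cite{KMP}. Homomorphisms preserve degrees.

Let $\widehat S\supset S$ be the ring of power series in the $q^\beta$, $\beta\in\mathbb N\Sigma$. The $D$-modules with constant coefficients are
\[
N=S\otimes H\ \subset\ \widehat N=\widehat S\otimes H,\qquad\nabla_\lambda=\hbar\,\partial_\lambda+D_\lambda\cup.
\]
The following lemma will be applied to both sides of the conjecture.

\begin{lem}\label{rigid}
Let $N'$ be a nonnegatively graded $D$-module with an element $1$ of degree $0$. Suppose there is an isomorphism of $D$-modules $\iota:N'/\hbar N'\to N/\hbar N$ with $\iota(1)=1$. If $F:N'\to\widehat N$ is a homomorphism and $F(1)$ is a unit of $S$, then $F$ maps $N'$ isomorphically onto $N$.
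\end{lem}
\begin{proof}
Let $N''\subset N'$ be the $D$-submodule generated by $1$. Then $F(N'')\subset N$. For ample $\lambda$, the powers of $D_\lambda$ span $H/\hbar H$ over the fraction field of $\mathbb C[\mathfrak a]$, by the localization theorem. So there is a nonzero $\delta\in\mathbb C[\mathfrak a]$ with $\delta N'\subset N''+\hbar N'$. Iterating, we get
\[
\delta^kN'\subset N''+\hbar^kN'\qquad\text{for all }k\geq1.
\]
Hence for $\eta\in N'$, the image of $F(\eta)$ in $(\widehat S/S)\otimes(H/\hbar^kH)$ is killed by $\delta^k$. This module is free over $\mathbb C[\mathfrak a]$, so the image is zero. Taking $k$ larger than the degree of $\eta$ gives $F(\eta)\in N$.

Modulo $\hbar$, the maps $F$ and $F(1)\iota$ agree on $N''$. They therefore agree everywhere, since $N/\hbar N$ has no $\delta$-torsion. Thus $F$ is an isomorphism modulo $\hbar$, and it is onto $N$ by the graded Nakayama lemma. As $N$ has no $\hbar$-torsion, $\ker F=\hbar\ker F$, and so $\ker F=0$.
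\end{proof}

\subsection{The finite $W$-algebra}
Let $\mathcal W_\hbar$ be the Rees algebra of the finite $W$-algebra $U(\mathfrak g^\vee,e)$ for the Kazhdan filtration, with $\hbar$ in degree $2$. It is nonnegatively graded, it is commutative modulo $\hbar$, and its center contains $\mathbb C[\mathfrak a]^W$. The quantization dual to $X$ is
\[
\mathscr A=\mathcal W_\hbar\otimes_{\mathbb C[\mathfrak a]^W}\mathbb C[\mathfrak a],
\]
see \cite{HKM}. Let $\mathscr A=\bigoplus_\beta\mathscr A_\beta$ be its decomposition into $\mathfrak z$-weight spaces.

The next theorem collects results from Sections 3 and 4 of \cite{BGK}, combined with Kostant's identification $U(\mathfrak l^\vee,e)=\mathbb C[\mathfrak a]^{W_P}$ from \cite{Kostant}. The isomorphism in (2) is the equivariant Hikita isomorphism for $X$, see also \cite{HKM}.

\begin{thm}[\cite{BGK}]\label{pbw}
\leavevmode
\begin{enumerate}
\item The algebra $\mathcal W_\hbar$ has homogeneous generators whose ordered monomials form a $\mathbb C[\hbar]$-basis. They are indexed by a basis of the centralizer of $e$ consisting of $\mathfrak z$-weight vectors, and have the same weights. We call a generator positive or negative if its weight is in $\Sigma$ or $-\Sigma$, and we put the positive ones first and the negative ones last.
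\item Let $\mathscr I\subset\mathscr A$ be the left ideal generated by the negative generators. It is spanned over $Z$ by the ordered monomials containing a negative generator. Its part $\mathscr I_0$ of weight zero is an ideal of $\mathscr A_0$, and $B(\mathscr A):=\mathscr A_0/\mathscr I_0$ is isomorphic to $H$ as a graded $Z$-algebra.
\item $V=\mathscr A/\mathscr I$ is a free right $H$-module. The ordered monomials in the positive generators form a basis.
\item The class $D_\lambda$ has a unique lift $u_\lambda\in\mathscr A_0$ of degree $2$, and $[u_\lambda,b]=\hbar(\lambda,\beta)b$ for $b\in\mathscr A_\beta$.
\end{enumerate}
\end{thm}

In particular there are $m(d)\geq1$ generators of weight $d$, and $\Sigma$ is the set of positive equivariant roots in the sense of \cite{KMP}.

\subsection{Traces on the Verma module}\label{verma}
Following \cite{KMP}, let $M=M(\mathscr A)$ be the quotient of $S\otimes\mathscr A_0$ by the $S$-span of the elements
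\begin{equation}\label{relations}
bb'-q^\beta b'b,\qquad\beta\in\mathbb N\Sigma,\quad b\in\mathscr A_\beta,\quad b'\in\mathscr A_{-\beta}.
\end{equation}
It is a $D$-module with $\nabla_\lambda=\hbar\,\partial_\lambda+u_\lambda$, where $u_\lambda$ acts by left multiplication. It is denoted by $M_{\mathrm{reg}}$ in \cite{KMP}.

We first reduce modulo $\hbar$. The relation (\ref{relations}) becomes $(1-q^\beta)bb'$. This is zero for $\beta=0$, and lies in the image of $S\otimes\mathscr I_0$ otherwise. Conversely, an ordered monomial in $\mathscr I_0$ begins with a positive generator $b$, of some weight $d\in\Sigma$. It therefore has the form $bb'$ with $b'\in\mathscr A_{-d}$, and it vanishes in $M/\hbar M$ because $1-q^d$ is invertible. So the projection $\mathscr A_0\to H$ induces an isomorphism of $D$-modules
\begin{equation}\label{modh}
M/\hbar M\simeq N/\hbar N.
\end{equation}

Next, each weight space $V_\mu$ is a graded free module of finite rank over the commutative ring $H$, and $\mathscr A_0$ acts on it $H$-linearly. Define an $S$-linear map $\Tr:S\otimes\mathscr A_0\to\widehat N$ by
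\[
\Tr(b)=\sum_{\mu\in\mathbb N\Sigma}q^\mu\tr_H(b\mid V_\mu).
\]
It kills (\ref{relations}), since $\tr_H(bb'\mid V_\mu)=\tr_H(b'b\mid V_{\mu-\beta})$. It commutes with $\nabla_\lambda$, since $u_\lambda$ acts on $V_\mu$ as the element $D_\lambda+\hbar(\lambda,\mu)$ of $H$. Finally, $\Tr(1)$ is the generating function of the ranks of the $V_\mu$, which is given by Theorem \ref{pbw}(3). From (\ref{modh}) and Lemma \ref{rigid} we conclude:

\begin{thm}\label{trace side}
The map $\Tr$ is an isomorphism of $D$-modules $M\to N$, and
\[
\Tr(1)=\prod_{d\in\Sigma}(1-q^d)^{-m(d)}.
\]
\end{thm}

\begin{rem}
That traces on Verma modules are rational functions of $q$ goes back to Etingof and Stryker \cite{ES}. What we need is the stronger statement that the trace is an isomorphism over all of $S\otimes Z$.
\end{rem}

\section{Quantum $D$-module of $T^*\mathcal P$}\label{quantum}

We now pass to the geometric side. Let $c_1=c_1(T\mathcal P)$. Throughout, a stable map of degree $\beta$ is counted with the weight $(-1)^{(c_1,\beta)}q^\beta$. This is the usual shift by the canonical theta characteristic, see \cite{MO}.

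\subsection{Quantum multiplication by divisors}
A stable map to $X$ lies in a fiber of the moment map $\mu:X\to\mathfrak g^*\simeq\mathfrak g$, which is projective. So the evaluation maps $\ev_1,\ev_2:\overline M_{0,2}(X,\beta)\to X$ are proper. For $\beta\neq0$ the virtual class is divisible by $\hbar$, see \cite{BMO}. We may thus write
\[
D_\lambda\ast{}=D_\lambda\cup{}+\hbar L_\lambda,\qquad L_\lambda=\sum_{\beta\ne0}q^\beta L_\lambda^\beta,\quad L_\lambda^\beta\in\operatorname{End}_Z(H).
\]
Su computed $L_\lambda$ in the stable basis $\{\stab(x)\}$ of Maulik and Okounkov \cite{MO}.

\begin{thm}[\cite{Su}]\label{su}
For $w\in W$,
\[
L_\lambda\stab(wW_P)=\sum_{\alpha\in R^+\setminus R_P^+}(\lambda,\alpha^\vee)\frac{q^{d(\alpha)}}{1-q^{d(\alpha)}}\Big(\stab(w\sigma_\alpha W_P)+\frac{\sigma_\alpha\pi}{\pi}\stab(wW_P)\Big).
\]
\end{thm}

The overall sign differs from \cite{Su} because our $P$ contains the negative Borel subgroup. The localization calculation in \cite{Su} also produces the factor $(-1)^{(c_1,\beta)}$ in degree $\beta$. This factor is not always $1$, and it is cancelled by our choice of weights.

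\begin{lem}\label{integer}
Each $c(d)$ is an integer.
\end{lem}
\begin{proof}
As observed in \cite{Su}, $\sum_{d(\alpha)=d}\sigma_\alpha\pi$ is anti-invariant under $W_P$ and has the same degree as $\pi$, so $c(d)$ is a constant. Identify $\mathfrak a$ with $\mathfrak a^*$ by a $W$-invariant inner product. Then $\pi(\xi)$ is proportional to $\prod_{\beta\in R_P^+}(\xi,\beta^\vee)$, and
\begin{equation}\label{evaluate}
c(d)=\sum_{d(\alpha)=d}\frac{\pi(\sigma_\alpha\xi)}{\pi(\xi)}\qquad\text{whenever }\pi(\xi)\ne0.
\end{equation}
If $\xi$ is the half sum of $R^+$, each term is an integer by Weyl's dimension formula for $R_P$.
\end{proof}

Theorem \ref{su} has two consequences for us. First, $L_\lambda\in S\otimes\operatorname{End}_Z(H)$. So we can define the \emph{specialized quantum $D$-module}
\[
Q=S\otimes H,\qquad\nabla_\lambda=\hbar\,\partial_\lambda+D_\lambda\ast,
\]
and we have $Q/\hbar Q=N/\hbar N$. For the second, let $Z_{(\hbar)}$ be the localization of $Z$ at the prime $(\hbar)$. Restriction to the fixed points identifies $H\otimes_ZZ_{(\hbar)}$ with $\bigoplus_xZ_{(\hbar)}$, and we write operators as matrices in these coordinates. Modulo $\hbar$, the class $\stab(x)$ restricts to a nonzero element at $x$ and to zero at the other fixed points. Hence
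\begin{equation}\label{diagonal}
(L_\lambda)_{xx}\equiv\sum_{d\in\Sigma}(\lambda,d)\,c(d)\frac{q^d}{1-q^d}\pmod\hbar.
\end{equation}

\subsection{The fundamental solution}
Let $\psi$ be the cotangent line class at the first marked point. For $\gamma\in H$, put
\[
\Psi_z(\gamma)=\gamma+\sum_{\beta\ne0}(-1)^{(c_1,\beta)}q^\beta\,\ev_{1*}\Big(\frac{\ev_2^*\gamma}{z-\psi}\cap[\overline M_{0,2}(X,\beta)]^{\mathrm{vir}}\Big),
\]
and extend $S$-linearly. The coefficient $\Psi_z^\beta(\gamma)$ of $q^\beta$ lies in $H[[z^{-1}]]$. If $z$ has degree $2$, then $\Psi_z$ preserves degrees. By the divisor equation and the topological recursion relation (see \cite{Givental}),
\begin{equation}\label{qde}
(z\,\partial_\lambda+D_\lambda\cup)\,\Psi_z(\gamma)=\Psi_z(D_\lambda\ast\gamma),\qquad\gamma\in H.
\end{equation}

The tangent weights of $\mathcal P$ at a fixed point $x$ are pairwise nonproportional roots. Each such weight $\omega$ is tangent to a unique $A$-invariant curve, which joins $x$ to $y=\sigma_\omega x$ and has weight $-\omega$ at $y$. The class $d\in\Sigma$ of this curve satisfies $x\lambda-y\lambda=(\lambda,d)\,\omega$. The next lemma is Givental's recursion \cite{Givental}, with its coefficient computed for $X$.

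\begin{lem}\label{recursion}
Each coefficient $\Psi^\beta_z(\gamma)|_x$ is a rational function of $z$. Apart from $z=0$, its poles are simple and lie at points $z=-t$, where $t=\omega/k$ for a tangent weight $\omega$ of $\mathcal P$ at $x$ and an integer $k\geq1$. With $y$ and $d$ as above,
\[
\operatorname*{Res}_{z=-t}\Psi_z(\gamma)|_x=\frac{\hbar+t}{k}\,U\,q^{kd}\,\Psi_{-t}(\gamma)|_y,\qquad U=\prod_\nu\Big(1+\frac{\hbar+t}{\nu}\Big),
\]
where $\nu$ runs over a finite list of nonzero elements of $\mathfrak a^*$.
\end{lem}
\begin{proof}
We compute $\Psi_z(\gamma)|_x$ by virtual localization \cite{GP}. The fixed maps that contribute land in $\mathcal P$ and send the first marked point to $x$. If this point lies on a contracted component, then $\psi$ is nilpotent on the fixed locus, and the contribution is a polynomial in $z^{-1}$.

Otherwise the first marked point is the point $0$ of a component $f:\mathbb P^1\to\mathcal P$ which covers an invariant curve $k$ times, with $f(0)=x$ and $f(\infty)=y$. Here $\psi=-t$. The tangent weight of this component at $\infty$ is $-t$, so the sum over all choices for the rest of the curve, including the smoothing of the node, is $\Psi_{-t}(\gamma)|_y$. This is defined because $\omega$ is not a tangent weight of $\mathcal P$ at $y$. The component itself contributes
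\[
\frac{(-1)^{k(c_1,d)}q^{kd}}{k\,(z+t)}\cdot\frac{\eu H^1(\mathbb P^1,f^*TX(-[0]))}{\eu'H^0(\mathbb P^1,f^*TX(-[0]))},
\]
where $\eu$ is the product of the weights and $\eu'$ omits the zero weights.

Along the zero section, $TX=T\mathcal P\oplus T^*\mathcal P$, and the second summand is twisted by $-\hbar$. Since $T\mathcal P$ is globally generated, only the first summand contributes to $H^0$ and only the second to $H^1$. The space $H^0$ has $k(c_1,d)$ weights $\nu$. Exactly one of them is zero, namely the weight of the vector field that rotates $\mathbb P^1$. The canonical bundle of $\mathbb P^1$ is $\mathcal O(-2[0])$ twisted by $t$, so by Serre duality the weights of $H^1$ are $-(\nu+\hbar+t)$. The signs cancel the factor $(-1)^{k(c_1,d)}$. The zero weight gives $\hbar+t$, and the other weights give $U$.
\end{proof}

\subsection{The specialization $z=\hbar$}
Fix $\beta$ and $\gamma$. By Lemma \ref{recursion}, there is a product $p(z)$ of factors $z$ and $z+\omega/k$ such that $p(z)\Psi_z^\beta(\gamma)$ restricts to a polynomial in $z$ at every fixed point. Restriction to the fixed points is injective, so $p(z)\Psi_z^\beta(\gamma)\in H[z]$. We may therefore set
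\[
\Psi=\Psi_z|_{z=\hbar},
\]
and $p(\hbar)\Psi^\beta(\gamma)\in H$.

We claim that $\Psi^\beta(\gamma)\in H$. As $H$ is free over $Z$, we only have to exclude poles along the hyperplanes $\hbar+\omega/k=0$ and $\hbar=0$. At the generic point of each of them, all nonzero elements of $\mathbb C[\mathfrak a]$ are invertible. By the localization theorem it is then enough to examine the restrictions $\Psi(\gamma)|_x$. We treat the two kinds of hyperplanes in turn.

\subsubsection{Case $\hbar+t=0$, where $t=\omega/k$}
There is nothing to check unless $\omega$ is a tangent weight of $\mathcal P$ at $x$. In that case, subtracting the polar part given by Lemma \ref{recursion}, we can write
\begin{equation}\label{polar}
\Psi_z(\gamma)|_x=\Psi'+\frac{\hbar+t}{z+t}\cdot\frac Uk\,q^{kd}\,\Psi_{-t}(\gamma)|_y.
\end{equation}
The coefficients of $\Psi'$, and those of $\Psi_z(\gamma)|_y$, lie in the localization of $Z[z]$ at the prime $(z+t,\hbar+t)$. When $z=\hbar$, the fraction $(\hbar+t)/(z+t)$ becomes $1$. So $\Psi(\gamma)|_x$ has no pole along $\hbar+t=0$.

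\subsubsection{Case $\hbar=0$}
Take $\lambda$ ample. The coefficient of $q^\beta$ in (\ref{qde}) gives
\[
\big(\hbar(\lambda,\beta)+x\lambda-y\lambda\big)\Psi^\beta_{xy}=\hbar\sum_{\beta'\ne0}\big(\Psi^{\beta-\beta'}L_\lambda^{\beta'}\big)_{xy}.
\]
If $x\ne y$, the factor on the left is a unit of $Z_{(\hbar)}$. If $x=y$ and $\beta\neq0$, it is a nonzero constant times $\hbar$. By induction on $\beta$, all entries of $\Psi^\beta$ lie in $Z_{(\hbar)}$, and the off-diagonal entries are divisible by $\hbar$. This proves the claim.

The same equation gives $\partial_\lambda\Psi_{xx}\equiv\Psi_{xx}(L_\lambda)_{xx}$ modulo $\hbar$. By (\ref{diagonal}), we get
\[
\Psi(1)|_x\equiv\Psi_{xx}\equiv\prod_{d\in\Sigma}(1-q^d)^{-c(d)}\pmod\hbar.
\]
Now $\Psi(1)$ has degree $0$ and has coefficients in $H$, so it lies in $\widehat S$. Hence this congruence is an equality. By (\ref{qde}), $\Psi:Q\to\widehat N$ is a homomorphism of $D$-modules. Lemmas \ref{integer} and \ref{rigid} now give

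\begin{thm}\label{quantum side}
The map $\Psi$ is an isomorphism of $D$-modules $Q\to N$, and
\[
\Psi(1)=\prod_{d\in\Sigma}(1-q^d)^{-c(d)}.
\]
\end{thm}

\subsection{The quantum Hikita isomorphism}
By Theorems \ref{trace side} and \ref{quantum side}, the map
\[
\Theta=\Psi^{-1}\circ\Tr
\]
is an isomorphism, and $\Theta(1)$ is as stated in Theorem \ref{main}. For uniqueness, let $F$ be an automorphism of the $D$-module $N$. Its matrix over the fraction field of $Z$ satisfies
\[
\big(\hbar(\lambda,\beta)+x\lambda-y\lambda\big)F^\beta_{xy}=0.
\]
So $F$ is diagonal and independent of $q$. Since $F(1)$ has degree $0$, all the diagonal entries are equal to one complex number. This completes the proof of Theorem \ref{main}.

\subsection{Calculation of the exponents}
It remains to compare $c(d)$ with $m(d)$. Let $\mathbb O\mapsto\mathbb O^t$ be the Lusztig--Spaltenstein duality on the nilpotent orbits of $\mathfrak g^\vee$. Its image is the set of special orbits. We normalize the Springer correspondence so that the principal orbit goes to the trivial representation, and write $\mathbf a(E)$ for Lusztig's $a$-invariant of an irreducible $W$-module $E$. Let $\mathbb O$ now be the orbit of $e$. We use the following standard facts, for which see Chapter III of \cite{Spaltenstein}, Chapters 4, 5 and 13 of \cite{Lusztig}, and Chapters 11--13 of \cite{Carter}.

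\begin{thm}[\cite{Spaltenstein}, \cite{Lusztig}]\label{orbits}
\leavevmode
\begin{enumerate}
\item The orbit $\mathbb O$ lies in the closure of $\mathbb O^{tt}$, and it equals $\mathbb O^{tt}$ if and only if it is special.
\item The orbit $\mathbb O^t$ is the Richardson orbit of $\mathfrak l^\vee$. Its Springer representation is the irreducible $W$-module $E$ generated by $\pi$. Moreover,
\[
\mathbf a(E)=|R_P^+|,\qquad\mathbf a(E\otimes\sgn)=|R^+|-\tfrac12\dim\mathbb O^{tt}.
\]
\item The element $\sum_{\alpha\in R^+}\sigma_\alpha$ acts on $E$ by the scalar $\mathbf a(E\otimes\sgn)-\mathbf a(E)$.
\end{enumerate}
\end{thm}

\subsubsection{The sum of the exponents}
The centralizer of $e$ has dimension $\dim\mathfrak a+2\sum_dm(d)$, so $\sum_dm(d)=|R^+|-\frac12\dim\mathbb O$. On the other hand, $\sigma_\beta\pi=-\pi$ for $\beta\in R_P^+$. Applying $\sum_{\alpha\in R^+}\sigma_\alpha$ to $\pi$ and using Theorem \ref{orbits}, we find $\sum_dc(d)=\mathbf a(E\otimes\sgn)$. This proves

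\begin{prop}\label{sum}
We have
\[
\sum_{d\in\Sigma}\big(m(d)-c(d)\big)=\tfrac12\big(\dim\mathbb O^{tt}-\dim\mathbb O\big).
\]
In particular the sum is nonnegative, and it vanishes if and only if $e$ is special.
\end{prop}

For $d\in\Sigma$, let $\mathfrak k_d=\bigoplus_{j\in\mathbb Z}\mathfrak g^\vee_{jd}$. This is a reductive Lie algebra, and $\mathfrak l^\vee$ is a maximal proper Levi subalgebra of it. The numbers $c(jd)$ and $m(jd)$ are the same for $\mathfrak k_d$ as for $\mathfrak g^\vee$. We will also apply Proposition \ref{sum} to $\mathfrak k_d$.

\subsubsection{Individual exponents}
Let $\rho_P$ be the half sum of $R_P^+$. We may take $h=2\rho_P$ as the semisimple element of an $\mathfrak{sl}_2$-triple through $e$. Since $(h,\beta^\vee)$ is even for $\beta\in R_P$, pairing with $h$ defines a homomorphism $H_2(X,\mathbb Z)\to\mathbb Z/2$. We call $d$ even if it lies in the kernel, that is, if the eigenvalues of $h$ on $\mathfrak g_d^\vee$ are even.

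\begin{lem}\label{even}
If $d$ is even, then $c(d)=m(d)$.
\end{lem}
\begin{proof}
For $d(\alpha)=d$, the number $n_\alpha=(\rho_P,\alpha^\vee)$ is an integer. By the representation theory of $\mathfrak{sl}_2$, $m(d)$ is the number of such $\alpha$ with $n_\alpha=0$. Take $\xi=\rho_P$ in (\ref{evaluate}). The terms with $n_\alpha=0$ are equal to $1$, and we show that the others vanish.

The vector $\sigma_\alpha\rho_P=\rho_P-n_\alpha\alpha$ pairs integrally with $R_P^\vee$. Suppose $\pi(\sigma_\alpha\rho_P)\ne0$. Then its orthogonal projection to the span of $R_P$ is a regular integral weight of $R_P$, and so has length at least $|\rho_P|$. But $|\sigma_\alpha\rho_P|=|\rho_P|$. Hence $\sigma_\alpha\rho_P$ lies in the span of $R_P$, which forces $n_\alpha=0$.
\end{proof}

\begin{lem}\label{divisible}
If $d$ is divisible in $H_2(X,\mathbb Z)$ by an integer $k\geq2$, then $c(d)=m(d)$.
\end{lem}
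\begin{proof}
By Lemma \ref{even} we may assume that $d$ is not even, so $k\geq3$. The coefficients of a positive coroot in the simple coroots are at most $6$. Hence $jd\notin\Sigma$ for $j\geq3$. Since $2d$ is even, Proposition \ref{sum} and Lemma \ref{even} reduce the claim to showing that $e$ is special in $\mathfrak k_d$. Only the simple factor $\mathfrak k$ containing $\mathfrak g_d^\vee$ matters, because $e$ is principal in the others.

Suppose $2d\notin\Sigma$. Then $\mathfrak g_d^\vee$ is the abelian nilradical of a maximal parabolic subalgebra of $\mathfrak k$. If $\mathfrak k$ is not of type $A$, then as a module over the Levi subalgebra it is one of the following: the vector representation of $\mathfrak{so}_n$, the symmetric or exterior square of the vector representation of $\mathfrak{sl}_n$, a half-spin representation of $\mathfrak{so}_{10}$, or a $27$-dimensional representation of $E_6$. On each of these, $h$ has even eigenvalues, contrary to our assumption. So $\mathfrak k$ is of type $A$, where every orbit is special.

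Suppose $2d\in\Sigma$. Then $k=3$, and there is a coroot whose coefficients outside $I$ are divisible by $6$ and not all zero. This happens only in a component of type $E_8$ in which $I$ omits just the trivalent node. There $\mathfrak k_d$ has type $E_6+A_2$, and $e$ has type $A_4+A_1$ in $\mathfrak k=E_6$. This orbit is special, see Section 13.4 of \cite{Carter}.
\end{proof}

If $d$ is primitive, apply Proposition \ref{sum} to $\mathfrak k_d$. By Lemma \ref{divisible} only the term of $d$ survives, so $m(d)-c(d)\geq0$. Thus $c(d)\le m(d)$ for all $d\in\Sigma$. By Proposition \ref{sum}, equality holds for all $d$ exactly when $e$ is special. In that case $\Theta$ is normalized. Otherwise $\Theta(1)^{-1}$ is a nonconstant polynomial, and no constant multiple of $\Theta$ is normalized. This proves Theorem \ref{special}.

\begin{rem}
\leavevmode
\begin{enumerate}
\item The numbers $c(d)$ were computed in type $A$ in \cite{Su}. The argument above gives them in all types: $c(d)=m(d)$ unless $d$ is primitive, and then $m(d)-c(d)$ is half the codimension of the orbit of $e$ in the closure of its double dual, both taken in $\mathfrak k_d$.
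\item Let $\mathcal P$ be the quadric of dimension $2n-1$, $n\geq2$, with $G$ of type $B_n$. Then $e\in\mathfrak{sp}_{2n}$ has Jordan type $(2n-2,1,1)$. The roots $\epsilon_1\pm\epsilon_j$ have degree $1$, the root $\epsilon_1$ has degree $2$, and $m(1)=m(2)=c(2)=1$. As $\pi$ is odd in $\epsilon_j$, the terms of $\epsilon_1+\epsilon_j$ and $\epsilon_1-\epsilon_j$ cancel, and $c(1)=0$. So $\Theta(1)=(1-q)^{-1}$.
\end{enumerate}
\end{rem}

\section{Parabolic Slodowy varieties}\label{slodowy}

Fix $K\subset\Delta$, with Weyl group $W_K$. Let $e_K=\sum_{\alpha\in K}e_\alpha\in\mathfrak g$ be a sum of simple root vectors, and let $X_K$ be the preimage under $\mu$ of the Slodowy slice at $e_K$. We assume $X_K\ne\emptyset$. It is preserved by the subtorus $T_K\subset T$ with
\[
H^*_{T_K}(\mathrm{pt})=Z_K:=Z/(\hbar-\alpha\mid\alpha\in K).
\]
We will define quotients $Q_K$ and $M_K$ of $Q$ and $M$, and show that both correspond to the same quotient of $N$.

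\subsection{Fixed points}
No root vanishes in $Z_K$, so $T_K$ and $A$ have the same fixed points in $\mathcal P$. The only $T_K$-fixed point of the slice is $e_K$. Hence the fixed points of $X_K$ are the covectors $e_K\in T_x^*\mathcal P$, where $x$ runs over
\[
F_K=\{x\in W/W_P\mid-\alpha\text{ is a tangent weight of $\mathcal P$ at $x$ for all }\alpha\in K\}.
\]
A $T_K$-equivariant class on $X$ has the same restriction to this covector as to $x$, because the line through the covector is fixed pointwise.

For ample $\lambda$, we have $x\in F_K$ if and only if $(x\lambda,\alpha^\vee)<0$ for all $\alpha\in K$. So $F_K$ is a set of representatives for the free $W_K$-orbits on $W/W_P$. For $x\in F_K$ and $v\in W_K$, a reduced word for $v$ gives a chain of invariant curves from $x$ to $vx$. Its total class $d(x,v)\in\mathbb N\Sigma$ is determined by
\begin{equation}\label{chain}
vx\lambda-x\lambda=\hbar\,(\lambda,d(x,v))\quad\text{in }Z_K,\qquad\lambda\in\mathfrak z.
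\end{equation}
Define $\tau:N\to(S\otimes Z_K)^{F_K}$ by
\[
\tau_x(\gamma)=\sum_{v\in W_K}(-1)^{l(v)}q^{d(x,v)}\,\gamma|_{vx}.
\]
The functionals $\tau_x$ involve disjoint sets of fixed points. They are therefore linearly independent over the fraction field of $S\otimes Z_K$.

\subsection{Quantum side}
The slice is transversal to $\mu$, and stable maps lie in fibers of $\mu$. So restriction to $X_K$ respects quantum multiplication when degrees are recorded in $H_2(X,\mathbb Z)$, as in \cite{BMO}. Let $Q_K$ be the image of $Q$ in the specialized quantum $D$-module of $X_K$. The $Z_K$-module $H_{T_K}^*(X_K)$ is free, see \cite{HKM}. Hence the kernel of $Q\to Q_K$ consists of the classes whose restrictions to $F_K$ vanish in $S\otimes Z_K$.

\begin{lem}\label{pair}
Let $\alpha\in\Delta$, and suppose $\gamma\in H$ restricts to zero at every point of $F_{\{\alpha\}}$. Let $x\in F_{\{\alpha\}}$, and let $d$ be the class of the invariant curve from $x$ to $\sigma_\alpha x$. Then
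\[
\Psi(\gamma)|_x\equiv q^d\,\Psi(\gamma)|_{\sigma_\alpha x}\pmod{\hbar-\alpha}.
\]
\end{lem}
\begin{proof}
Work equivariantly for $T_{\{\alpha\}}$. We may compute $\Psi_z(\gamma)|_x$ by restricting to the covector $e_\alpha\in T_x^*\mathcal P$. Every stable map through this covector lies in $\mu^{-1}(e_\alpha)$. The class $\gamma$ vanishes at all fixed points of this fiber, so its restriction to the fiber is torsion. Since $Z_{\{\alpha\}}$ is a domain, $\Psi_z(\gamma)|_x$ vanishes on $\hbar=\alpha$, identically in $z$.

Now use (\ref{polar}) with $k=1$ and $t=-\alpha$. Setting $\hbar=\alpha$ shows that $\Psi'$ vanishes on $\hbar=\alpha$. Setting first $z=\hbar$ and then $\hbar=\alpha$, so that $U=1$, gives the congruence.
\end{proof}

\begin{prop}\label{kernel Q}
The kernel of $Q\to Q_K$ is $\ker(\tau\circ\Psi)$.
\end{prop}
\begin{proof}
The quotients of $Q$ by the two kernels are torsion free $S\otimes Z_K$-modules, so we may compare the kernels over the fraction field of $S\otimes Z_K$. There both have codimension $|F_K|$. The first is spanned by the classes $[y]$ with $y\notin F_K$, where $[y]$ is the pullback to $X$ of the class of the point $y\in\mathcal P$.

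Given such a $y$, choose $\alpha\in K$ with $y\notin F_{\{\alpha\}}$. Each free $W_K$-orbit splits into pairs $\{x',\sigma_\alpha x'\}$ with $x'\in F_{\{\alpha\}}$. By Lemma \ref{pair} and (\ref{chain}), the two terms of $\tau_x\Psi([y])$ coming from a pair cancel. So the first kernel is contained in the second, and they are equal.
\end{proof}

\subsection{Trace side}
Let $\mathcal D$ be the universal algebra of global twisted differential operators on the flag variety of $\mathfrak g^\vee$ of type $K$. The parabolic $W$-algebra $\mathscr A_K$ is the Rees algebra of its quantum Hamiltonian reduction at $e$. It is a graded $Z_K$-algebra which quantizes the dual of $X_K$, and it receives a homomorphism of $Z$-algebras $\mathscr A\to\mathscr A_K$, see \cite{HKM}. Define $M(\mathscr A_K)$ by the relations (\ref{relations}). Let $M_K$ be the image of $M$ in the quotient of $M(\mathscr A_K)$ by its $S\otimes Z_K$-torsion.

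Let $p=(a,1)$ be a very general point of $\Spec Z_K$ with $\hbar=1$. We indicate specialization at $p$ by a subscript. The weight $a$ of $\mathfrak g^\vee$ is regular with integral Weyl group $W_K$, and $\mathcal D_p$ is the quotient of $U(\mathfrak g^\vee)$ by the maximal ideal with central character $a$. The algebra $H_p$ is a product of copies of $\mathbb C$ indexed by $W/W_P$. Accordingly, $V_p$ is a direct sum of Verma modules $V(x)$.

\begin{thm}[\cite{BLPW}, \cite{HKM}, \cite{Backelin}, \cite{Losev}]\label{category O}
\leavevmode
\begin{enumerate}
\item The map $\mathscr A_p\to\mathscr A_{K,p}$ is surjective, and the corresponding quotient $B(\mathscr A_{K,p})$ of $B(\mathscr A_p)$ has dimension $|F_K|$.
\item There is an exact functor from the $\mathfrak g^\vee$-modules in category $\mathcal O$ with central character $a$ to category $\mathcal O$ for $\mathscr A_p$. It sends the Verma module with Harish-Chandra parameter $w^{-1}a$ to $V(wW_P)$, and it sends $\mathcal D_p$-modules to $\mathscr A_{K,p}$-modules.
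\end{enumerate}
\end{thm}

In (1), surjectivity comes from the exactness of Hamiltonian reduction. At a generic parameter, the dimension of $B$ is the number of torus fixed points on the dual resolution by Section 5 of \cite{BLPW}, and these points are matched with $F_K$ in \cite{HKM}. The functor in (2) is Backelin's Whittaker functor \cite{Backelin} followed by Losev's equivalence, Theorem 4.1 of \cite{Losev}. The former can only enlarge annihilators, and the latter respects them.

\begin{prop}\label{kernel M}
The kernel of $M\to M_K$ is $\ker(\tau\circ\Tr)$.
\end{prop}
\begin{proof}
Both kernels are graded, and the quotients are torsion free over $S\otimes Z_K$. So it is enough to compare them at the generic point of $\{\hbar=1\}\subset\Spec Z_K$, over the fraction field of $S$. All the data are defined over a countable field, so we may replace the generic point by $p$.

Let $x=wW_P\in F_K$. The parameters $w^{-1}v^{-1}a$, $v\in W_K$, form one regular block of category $\mathcal O$ for $\mathfrak g^\vee$. The simple module with dominant parameter in this block is killed by the maximal ideal, so it is a $\mathcal D_p$-module. By the Weyl character formula for the block, its class is the alternating sum of the Verma modules. Theorem \ref{category O}(2) turns it into an $\mathscr A_{K,p}$-module of class
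\[
\pm\sum_{v\in W_K}(-1)^{l(v)}[V(vx)].
\]
Form its graded trace as in Subsection \ref{verma}, using the generalized eigenspaces of the $u_\lambda$. Traces are additive on exact sequences, so by (\ref{chain}) the result is $\pm\tau_x\circ\Tr$. Thus each $\tau_x\circ\Tr$ factors through $M(\mathscr A_{K,p})$.

By Theorem \ref{category O}(1), $M(\mathscr A_{K,p})$ is a quotient of $M_p$, hence finitely generated over $S$. Its fiber at $q=0$ is a quotient of $B(\mathscr A_{K,p})$, so its rank is at most $|F_K|$. The $|F_K|$ independent functionals $\tau_x\circ\Tr$ therefore form a basis of its dual over the fraction field of $S$.
\end{proof}

Since $\Psi\circ\Theta=\Tr$, Propositions \ref{kernel Q} and \ref{kernel M} show that $\Theta$ carries one kernel onto the other. This proves Theorem \ref{refined}.

When $P$ is a Borel subgroup, $X_K$ is the Slodowy variety of $e_K$, and its dual is the cotangent bundle of a flag variety of $\mathfrak g^\vee$. Here $e=0$ is special, so the isomorphism of Theorem \ref{refined} is normalized. This is the refined form of the conjecture for the pairs of Theorem \ref{main} with the two sides exchanged.

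\end{document}
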